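\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}
\newcommand{\MM}{\mathcal M}
\newcommand{\St}{\mathcal S_\Lambda}
\newcommand{\mm}{\mathfrak m}
\newcommand{\be}{\mathbf e}
\newcommand{\ep}{\varepsilon}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator*{\osc}{osc}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Energy identity for biharmonic mappings into closed manifolds]{Energy identity for stationary biharmonic mappings into closed manifolds in supercritical dimensions}
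\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Guo, Wang and Xiang proved the energy identity for stationary biharmonic maps into spheres in dimensions $n\ge5$. We prove it for every closed target manifold, and show that on suitable transversal slices the bubbles are joined without necks. The proof rests on a uniform $W^{4,1}$ estimate for stationary biharmonic maps. More generally, we bound $\na^ju$ in $L^{4/j}$ for every $j\ge1$. These exponents are sharp.
\end{abstract}

\maketitle

\section{Introduction and main results}

When critical points of a geometric energy converge weakly but not strongly, one expects the lost energy to be exactly that of the bubbles which split off. In supercritical dimensions this energy identity is hard to prove, because energy concentrates along a set of positive dimension. For stationary harmonic maps it is due to Lin and Rivi\`ere \cite{LR} when the target is a sphere, and to Naber and Valtorta \cite{NV} in general. For stationary biharmonic maps, Guo, Wang and Xiang \cite{GWX} recently treated spheres and left general targets open. This paper settles the general case.

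We begin with the definitions. Throughout, $n\ge5$, $\Omega\subset\R^n$ is a bounded domain, and $N\subset\R^m$ is a smooth compact submanifold without boundary. The extrinsic bienergy of $u\in H^2(\Omega,N)$ is
\[
E(u,\Omega)=\int_\Omega|\Delta u|^2dx .
\]
Let $\Pi(u)$ be the orthogonal projection onto $T_uN$. The map $u$ is \emph{weakly biharmonic} if $\int\Delta u\cdot\Delta(\Pi(u)\varphi)=0$ for all $\varphi\in C_0^\infty(\Omega,\R^m)$.

\begin{definition}
A weakly biharmonic map $u$ is \emph{stationary} if $\frac{d}{dt}\big|_{t=0}E(u\circ(\mathrm{id}+t\xi),\Omega)=0$ for all $\xi\in C_0^\infty(\Omega,\R^n)$.
\end{definition}

Stationary maps satisfy the monotonicity formula of Chang--Wang--Yang \cite{CWY} and Angelsberg \cite{An}. Fix $x\in\Omega$, let $X$ be the position vector based at $x$, and put
\begin{gather*}
\Phi(x,r)=r^{4-n}\int_{B_r(x)}|\Delta u|^2+H(x,r),\\
H(x,r)=r^{3-n}\int_{\pa B_r(x)}\Big(\pa_X|\na u|^2+4|\na u|^2-4r^{-2}|\pa_Xu|^2\Big).
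\end{gather*}
For almost all $\rho<r$ with $B_{2r}(x)\subset\Omega$,
\begin{equation}\label{mono}
\Phi(x,r)-\Phi(x,\rho)=4\int_{B_r(x)\setminus B_\rho(x)}\Big(\frac{|\na\pa_Xu|^2}{|X|^{n-2}}+(n-2)\frac{|\pa_Xu|^2}{|X|^n}\Big).
\end{equation}

The regularity theory was developed in \cite{CWY} for spheres and by Wang \cite{W1,W2} for general targets; see also Struwe \cite{St}. In dimension four, weakly biharmonic maps are smooth. In higher dimensions, a stationary map $u$ is smooth outside a closed set $\sing(u)$ with $\HH^{n-4}(\sing(u))=0$. Scheven \cite{Sch} extended Lin's theory of defect measures \cite{Lin} to this setting. If stationary maps $u_k$ converge weakly to $u$ in $H^2$, then $u$ is weakly biharmonic and, along a subsequence,
\begin{equation}\label{defect}
|\Delta u_k|^2dx\wto|\Delta u|^2dx+\nu,\qquad \nu=\Theta\,\HH^{n-4}\llcorner\Sigma .
\end{equation}
Here $\Theta>0$ on $\Sigma$, and $\Sigma$ is countably $(n-4)$-rectifiable; see \cite{HY,GJXZ} and Section \ref{ss:red} below.

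The problem is to compute $\Theta$. In dimension four, where $\Sigma$ is discrete, this was done in \cite{WZ,HM,LaR}, and Liu and Yin \cite{LY} proved that there are no necks. For $n\ge5$, the argument of \cite{GWX} uses the conservation law of sphere-valued maps to bound third derivatives, and that paper also discusses orthogonal groups as targets. Our main result needs no symmetry of $N$.

\begin{theorem}\label{main}
Let $N$ be any closed manifold as above. Let $u_k\in H^2(\Omega,N)$ be stationary biharmonic maps which converge weakly to $u$ in $H^2(\Omega)$ and satisfy \eqref{defect}. Then for $\HH^{n-4}$-a.e.\ $x\in\Sigma$ there are finitely many nonconstant smooth biharmonic maps $\omega_1,\dots,\omega_l\colon\R^4\to N$ such that
\begin{equation}\label{identity}
\Theta(x)=\sum_{i=1}^lE(\omega_i,\R^4).
\end{equation}
These maps are bubbles of the sequence, and there are no necks between them, in the following sense. Identify $(T_x\Sigma)^\perp$ with $\R^4$. Along a subsequence there are $x_k\to x$, $\varrho_k\to0$, $z^i_k\to0$ and $r_k^i\to0$ with
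\begin{equation}\label{sep}
\frac{r_k^i}{r_k^{i'}}+\frac{r_k^{i'}}{r_k^{i}}+\frac{|z_k^i-z_k^{i'}|}{r_k^i+r_k^{i'}}\to\infty\qquad(i\ne i'),
\end{equation}
such that the remainders
\[
R_k(z)=u_k(x_k+\varrho_kz)-\sum_{i=1}^l\omega_i\Big(\frac{z-z_k^i}{r_k^i}\Big)
\]
are smooth on the unit ball $B_1^4\subset\R^4$ and satisfy
\begin{equation}\label{noneck}
\osc_{B_1^4}R_k\to0,\qquad \int_{B_1^4}|\na^jR_k|^{4/j}dz\to0\quad\text{for every }j\ge1 .
\end{equation}
\end{theorem}

We deduce this from an a priori estimate.

\begin{theorem}\label{est}
Let $u\in H^2(B_2,N)$ be a stationary biharmonic map with $E(u,B_2)\le\Lambda$. Then
\[
\int_{B_1\setminus\sing(u)}|\na^ju|^{4/j}dx\le C(n,N,\Lambda,j)\qquad\text{for every }j\ge1 .
\]
Moreover, $u\in W^{3,4/3}(B_1)\cap W^{4,1}(B_1)$, with norms bounded by $C(n,N,\Lambda)$.
\end{theorem}

The case $j=4$ is the biharmonic counterpart of the $W^{2,1}$ estimate conjectured by Lin and Rivi\`ere for stationary harmonic maps. That conjecture was proved very recently by Dai--Wang--Wang \cite{DWW} and Li \cite{Li}. Both proofs build on the annular regions of \cite{NV} and on estimates for the angular energy. We use neither. Our proof has three steps.

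\begin{enumerate}
\item We introduce an excess, which is small when $u$ is almost constant and its energy lies near an $(n-4)$-plane. By \eqref{mono}, there are few scales at which the energy is large and the excess is not small.
\item At a scale of small excess we linearize. Two things could prevent the excess from decaying: the width of the concentration set, and a logarithmic singularity of the linearized map. Positive width forces the excess to be much larger at smaller scales, on a set of definite size. Zero width rules out the logarithm, by a Pohozaev identity.
\item This alternative makes every positive power of the excess summable over scales, which gives Theorem \ref{est}. Theorem \ref{main} follows by slicing.
\end{enumerate}

Several ingredients come from earlier work. The first step is a cone-splitting argument in the style of Cheeger--Naber \cite{CN}, used for biharmonic maps in \cite{BL,GJXZ}. The harmonic approximation in the second step is modelled on Allard's regularity theorem \cite{Al1}. Tangential variations weighted by the squared distance to a plane, and an absorption argument for sums over scales, appear in \cite{DWW}. Centered second moments of the energy appear in \cite{Li}. The passage from a derivative estimate to the energy identity by slicing is the idea of \cite{LR}, followed in \cite{GWX}. On the slices we replace Lorentz duality by a profile decomposition, as in \cite{So}, and by Hedberg's interpolation argument \cite{He}.

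\section{Proof of the a priori estimate}

\subsection{Stationarity and the excess}

Put $d=n-4$ and write $x=(y,z)\in\R^d\times\R^4$. Both factors are regarded as subspaces of $\R^n$. Let
\[
P=\R^d\times\{0\},\qquad \mm=\HH^d\llcorner P,\qquad Q_r=B_r^d\times B_r^4 .
\]
The indices $\alpha,\beta$ refer to $y$, the indices $a,b$ refer to $z$, and repeated indices are summed. The coordinate vectors are $\be_i$. A \emph{dyadic} number is one of $1,\frac12,\frac14,\dots$. We fix a smooth function $\psi\colon[0,\infty)\to[0,1]$ which equals $1$ on $[0,\frac12]$ and is supported in $[0,1)$, and we put $\psi_\rho(z)=\psi(|z|/\rho)$.

To a map $u$ we associate
\begin{gather*}
e=|\na^2u|^2,\qquad \mu=e\,dx,\qquad \tau=|\na\na_yu|^2,\\
g_{ij}=\pa_iu\cdot\pa_ju,\qquad h_{ij}=\na\pa_iu\cdot\na\pa_ju,\qquad T=eI-4h .
\end{gather*}
For a sequence $u_k$ these quantities carry the index $k$. The matrix $h$ is nonnegative with trace $e$, and
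\[
T_{aa}=4\tau,\qquad T_{\alpha a}=-4h_{\alpha a},\qquad |h_{\alpha i}|\le\sqrt{\tau e}.
\]

The integral of $|\Delta u|^2-|\na^2u|^2$ does not change under compactly supported variations. Hence a stationary map is also critical for $\int e$ under inner variations, that is,
\begin{equation}\label{S1}
\int T:\na\xi=2\int\pa_{il}u\cdot\pa_ju\,\pa_{il}\xi^j\qquad\text{for all }\xi\in C_0^\infty(\Omega,\R^n).
\end{equation}
Since $2\pa_{il}u\cdot\pa_ju=\pa_ig_{lj}+\pa_lg_{ij}-\pa_jg_{il}$, this can be written as
\begin{equation}\label{S2}
\int T:\na\xi=\int g_{ij}\big(\pa_{ij}\divv\xi-2\pa_i\Delta\xi^j\big).
\end{equation}
The right-hand side is bounded by $C\int|\na u|^2|\na^3\xi|$.

Let $\St(\Omega)$ be the class of stationary biharmonic maps with $\mu(B_r(x))\le\Lambda r^d$ for all balls $B_r(x)\subset\Omega$. It is invariant under rescaling. By Scheven's Morrey estimate \cite[Lemma A.2]{Sch}, every stationary map on $\Omega$ belongs to $\St(\Omega')$ for $\Omega'\Subset\Omega$, with $\Lambda$ depending only on $n,N,\Omega',\Omega$ and a bound for $E(u,\Omega)$. Unless stated otherwise, constants depend on $n,N,\Lambda$ and on the exponents $j,p$ when these occur.

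Since $u$ is bounded, interpolation gives
\[
D(x,r):=r^{2-n}\int_{B_r(x)}|\na u|^2\le C+C\big(r^{-d}\mu(B_r(x))\big)^{1/2}.
\]
For $u\in\St$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{Hbound}
\int_r^{2r}|H(x,t)|\frac{dt}t\le C\big(D(x,2r)^{1/2}+D(x,2r)\big).
\end{equation}
So the averages of $|\Phi(x,\cdot)|$ over the intervals $(r,2r)$ are bounded. If $u\in\St(B_1(x))$, it follows from \eqref{mono} that
\begin{equation}\label{Wsum}
\sum_{r\le1/4\text{ dyadic}}W(x,r)\le C,\qquad W(x,r):=r^{-n}\int_{B_r(x)}\big(|\pa_Xu|^2+r^2|\na\pa_Xu|^2\big).
\end{equation}

We use the small energy theorem of \cite{W2,St,Sch} in the following form (see also \cite[Section 2]{CY}). There is $\ep_1(n,N)>0$ such that a stationary map with $\varrho^{-d}\int_{B_\varrho}(e+|\na u|^4)\le\ep_1$ is smooth in $B_{\varrho/4}$ and satisfies $\varrho^j|\na^ju|\le C(n,N,j)$ there.

\begin{lemma}\label{reg}
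There is $\ep_*=\ep_*(n,N)>0$ with the following property. If $u$ is stationary on $B_r(x)$ and $\mu(B_r(x))\le\ep_*r^d$, then $u$ is smooth in $B_{r/2}(x)$, and there
\[
r^j|\na^ju|\le C_jD(x,r)^{1/2}\le C_j'\quad(j\ge1),\qquad r^4|\Delta^2u|\le CD(x,r).
\]
The constants depend only on $n,N,j$.
\end{lemma}

\begin{proof}
We may work on $B_1$. By the Poincar\'e inequality there is an affine map $\ell$ with $\|u-\ell\|_{H^2}^2\le C\ep_*$. Its coefficients are bounded because $u$ is. The Gagliardo--Nirenberg inequality gives $\int|\na(u-\ell)|^4\le C\ep_*$. Hence $\varrho^{-d}\int(e+|\na u|^4)\le C\varrho^4+C\varrho^{-d}\ep_*$ on every ball of radius $\varrho$ in $B_1$. Choosing first $\varrho$ and then $\ep_*$, we obtain bounds for all derivatives of $u$ in $B_{3/4}$.

There $\Pi(u)\Delta^2u=0$. Differentiating $(I-\Pi(u))\na u=0$ three times, we see that $\Delta^2u$ is a sum of terms which are at least quadratic in $\na u,\na^2u,\na^3u$. Thus $u$ solves a linear system $\Delta^2u=\sum_{i=1}^3b_i\na^iu$ whose coefficients have bounded derivatives of all orders. Interior estimates for $u$ minus its mean give the first bound. The quadratic structure then gives the second.
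\end{proof}

Define the concentration set at scale $r$ by
\[
K_r=K_r(u)=\{x:\ \mu(B_r(x))>\ep_*r^d\}.
\]
By Fubini's theorem,
\begin{equation}\label{pack}
|K_t\cap B_r(x)|\le Ct^4\mu(B_{r+t}(x)).
\end{equation}
Moreover, there is $\lambda_0=\lambda_0(n,N)\le\frac14$ such that, when $B_{2r}(x)$ lies in the domain,
\begin{equation}\label{nest}
x\in K_t,\quad t\le\lambda_0r\quad\Longrightarrow\quad B_{r/4}(x)\subset K_r .
\end{equation}
Indeed, if some point of $B_{r/4}(x)$ is not in $K_r$, then Lemma \ref{reg} gives $e\le Cr^{-4}$ on $B_t(x)$, so $\mu(B_t(x))\le C\lambda_0^4t^d$.

The \emph{excess} is
\[
\EE(x,r)=D(x,r)+\min_L\ r^{2-n}\int_{B_r(x)}\dist(\cdot,L)^2d\mu,
\]
where $L$ ranges over affine $d$-planes. It is scale invariant, it is bounded on $\St$, and $r^{n-2}\EE(x,r)$ is monotone under inclusion of balls. The core of the paper is the following estimate.

\begin{proposition}\label{carl}
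If $u\in\St(B_4)$ and $p>0$, then
\[
\sum_{r\le1/8\ \mathrm{dyadic}}r^{-4}\int_{K_r\cap B_1}\EE(x,r)^p\,dx\le C(n,N,\Lambda,p).
\]
\end{proposition}

We first record a Caccioppoli inequality.

\begin{lemma}\label{cacc}
If $u$ is stationary on $Q_4$, then $\int_{Q_3}\tau\le C(n)\int_{Q_4}(|\na u|^2+|z|^2e)$.
\end{lemma}

\begin{proof}
Use \eqref{S2} with $\xi=\phi(y)^2\chi(z)z$, where $\phi,\chi$ are nonnegative cutoff functions, equal to $1$ on $B_3$ and supported in $B_4$. Then
\[
T:\na\xi=4\phi^2\chi\tau-8\phi\chi\,h(\na\phi,z)+\phi^2T(\na\chi,z).
\]
The last term is bounded by $C|z|^2e$. The middle one is bounded by $C\phi\chi|z|\sqrt{\tau e}\le\phi^2\chi\tau+C|z|^2e$.
\end{proof}

\subsection{Scales with large excess}

\begin{lemma}\label{few}
If $u\in\St(B_4)$ and $\delta>0$, then
\[
\sum_{r\le2^{-5}\ \mathrm{dyadic}}b(r)\le C(n,N,\Lambda,\delta),\qquad b(r):=r^{-4}\big|\{x\in K_r\cap B_2:\EE(x,r)>\delta\}\big| .
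\]
\end{lemma}

\begin{proof}
We claim that there is $c=c(n,N,\Lambda,\delta)>0$ such that every $u\in\St(B_9)$ with $0\in K_1$ and $\EE(0,1)>\delta$ satisfies
\[
\int_{B_1}W(x,8)\,d\mu(x)\ge c .
\]
Rescaling this inequality and integrating over its center gives $b(r)\le Cc^{-1}\int_{B_3}W(x,8r)\,d\mu(x)$. The lemma then follows from \eqref{Wsum}.

Suppose the claim fails along a sequence $u_k$ for which the integrals tend to zero. A subsequence of $\mu_k\llcorner B_1$ converges to a measure of mass at least $\ep_*$. By the Morrey bound, this measure vanishes on $(d-1)$-planes. Its support therefore contains affinely independent points $x_0,\dots,x_d$. By Chebyshev's inequality there are $x_{i,k}\to x_i$ with $W_k(x_{i,k},8)\to0$. Since $u_k$ is bounded in $H^2$, we get $(x-x_i)\cdot\na u_k\to0$ in $H^1(B_6)$ for each $i$.

Choose coordinates in which these points span $P$ and the new origin is the projection of the old one. Then $Q_2$ contains the old ball $B_1$, and $Q_3$ lies in the old ball $B_6$. Taking linear combinations gives
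\[
\na_yu_k\to0,\qquad z\cdot\na_zu_k\to0\qquad\text{in }H^1(Q_3).
\]
Any weak $H^2$ limit of $u_k$ is thus independent of $y$ and homogeneous of degree zero in $z$. Its Hessian energy on $B_\rho^4$ is independent of $\rho$, hence zero, so the limit is constant. Consequently $|\na u_k|^2$, $\tau_k$ and $h_k(z,z)$ tend to zero in $L^1(Q_3)$.

Now use \eqref{S2} with $\xi=\phi(y)\chi(|z|^2)z$. Here $\phi\in C_0^\infty(B_3^d)$ is nonnegative and equals $1$ on $B_2^d$, while $\chi'\le0$, $\chi'=-1$ on $[0,4]$, and $\chi=0$ on $[8,\infty)$. We have
\[
T:\na\xi=4\phi\chi\tau+2\phi\chi'\big(|z|^2e-4h(z,z)\big)-4\chi h(\na\phi,z).
\]
It follows that $\int_{Q_2}|z|^2e_k\to0$. So the excess on the old unit ball tends to zero, a contradiction.
\end{proof}

\subsection{Linearization at a scale with small excess}

\begin{lemma}\label{lin}
Let $u_k\in\St(Q_4)$ satisfy $\inf_k\mu_k(Q_1)>0$ and
\[
\int_{Q_4}\big(|\na u_k|^2+|z|^2e_k\big)\le\ep_k^2,\qquad 0<\ep_k\to0 .
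\]
Then the following hold along a subsequence.

{\rm(i)} There are a constant $\theta>0$ and a harmonic map $f\colon B_3^d\to\R^4$ with $\theta\int|f|^2\le1$ such that, as measures on $Q_3$,
\begin{equation}\label{limits}
e_k\wto\theta\mm,\qquad h_{k,ab}\wto\tfrac\theta4\delta_{ab}\mm,\qquad
\frac{z\,e_k}{\ep_k}\wto\theta f\mm,\qquad \frac{h_{k,\alpha a}}{\ep_k}\wto-\tfrac\theta4\pa_\alpha f^a\mm .
\end{equation}

{\rm(ii)} Let $\bar u_k$ be the mean of $u_k$ on $Q_4$. The maps $w_k=(u_k-\bar u_k)/\ep_k$ converge to a map $w$, weakly in $H^1(Q_3)$ and smoothly on compact subsets of $Q_3\setminus P$. There are a constant $c_n\neq0$, a map $q\in L^2(B_2^d,\R^m)$ and a function $q^*\in L^2(B_2^d)$ such that $\Delta^2w=c_nq\,\mm$ in $Q_2$, and
\begin{equation}\label{log}
|\na^jw(y,z)|\le\frac{q^*(y)}{|z|^j},\qquad \lim_{\rho\to0}\rho^j(\na^jw)(y,\rho z)=q(y)\na^j\log|z|
\end{equation}
for $j=1,2$, almost every $y\in B_2^d$, and $0<|z|<2$.
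\end{lemma}

\begin{proof}
By Lemma \ref{cacc} and the Cauchy--Schwarz inequality,
\begin{equation}\label{tilt}
\int_{Q_3}\tau_k+\int_{Q_3}|z|\sqrt{\tau_ke_k}\le C\ep_k^2 .
\end{equation}

(i) The four sequences in \eqref{limits} are bounded in $L^1(Q_3)$. We may assume that they converge, and their limits are supported in $P$. By \eqref{S2}, $\int T_k:\na\xi=O(\ep_k^2)$ for each fixed $\xi$. Let $\varphi\in C_0^\infty(Q_3)$.

The choice $\xi=\varphi\be_\alpha$ gives $\int e_k\pa_\alpha\varphi\to0$. Hence $e_k\wto\theta\mm$ with $\theta$ constant, and $\theta>0$ by hypothesis. The choice $\xi=\varphi z^a\be_b$ gives $\int\varphi T_{k,ab}\to0$, which is the second limit. For vector-valued $\varphi$ we have $|\ep_k^{-1}\int\varphi\cdot z\,e_k|\le(\int|\varphi|^2e_k)^{1/2}$. So the third limit has the form $\theta f\mm$ with $\theta\int|f|^2\le1$. The choice $\xi=\varphi z^a\be_\alpha$, together with \eqref{tilt}, gives
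\[
\int\big(z^ae_k\pa_\alpha\varphi-4\varphi h_{k,\alpha a}\big)=O(\ep_k^2),
\]
which identifies the fourth limit. Finally, $\xi=\phi(y)\psi_1(z)\be_a$ with $\phi\in C_0^\infty(B_3^d)$ gives $\int\psi_1h_{k,\alpha a}\pa_\alpha\phi=O(\ep_k^2)$. Thus $\Delta f=0$.

(ii) On compact sets disjoint from $P$, Lemma \ref{reg} gives $|\na^ju_k|=O(\ep_k)$ and $|\Delta^2u_k|=O(\ep_k^2)$. So a subsequence converges as stated, and $\Delta^2w=0$ off $P$. By \eqref{tilt}, both $w$ and $\na_yw$ lie in $H^1(Q_3)$.

Let $\chi\in C_0^\infty(Q_3)$ equal $1$ on $Q_{5/2}$, and put $F=\chi\Delta^2w$. Then $F$ and $\na_yF$ belong to $H^{-3}(\R^n)$. In terms of the dual variables $(\hat y,\hat z)$,
\[
\int\frac{(1+|\hat y|^2)\,|\widehat F|^2}{(1+|\hat y|^2+|\hat z|^2)^3}\,d\hat z\,d\hat y<\infty .
\]
Since $F$ has compact support in $P$, its Fourier transform is a polynomial in $\hat z$. For a nonconstant polynomial, the integral over $\hat z\in\R^4$ diverges. Hence $\widehat F$ depends only on $\hat y$. The integral over $\hat z$ then equals a constant times $|\widehat F(\hat y)|^2$. So $F$ is an $L^2$ function times $\mm$.

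Let $\Gamma$ be the multiple of $|x|^{-d}$ for which
\[
\int_{\R^d}\na^j\Gamma(y,z)\,dy=\na^j\log|z|\qquad(j=1,2).
\]
Then $\Delta^2\Gamma=c_n\delta_0$ with $c_n\ne0$. Write $F=c_nq\,\mm$. The difference $w-\Gamma*(q\,\mm)$ is biharmonic in $Q_{5/2}$, hence smooth there. Since $|\na^j\Gamma(y,z)|\le C(|y|+|z|)^{-d-j}$, the standard theorem on approximate identities gives \eqref{log}. One may take $q^*=C(1+Mq)$, where $M$ is the Hardy--Littlewood maximal operator and $C$ depends on $w$.
\end{proof}

\subsection{Decay of the excess}

The next estimate says that the excess decays, unless it is large at smaller scales on a substantial set.

\begin{proposition}\label{decay}
There is $C_0=C_0(n)$ with the following property. Given $p,\kappa>0$ and $0<\lambda\le\frac14$, there is $\delta=\delta(n,N,\Lambda,p,\kappa,\lambda)>0$ such that every $u\in\St(B_8)$ with $0\in K_\lambda$ and $\EE(0,8)\le\delta$ satisfies
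\begin{equation}\label{alt}
\EE(0,\lambda)^p\le\big(C_0\lambda^2\EE(0,8)\big)^p+\kappa\sum_{s\ \mathrm{dyadic}}s^{p-4}\int_{K_s\cap B_4}\EE(x,s)^p\,dx .
\end{equation}
\end{proposition}

\begin{proof}
The constant $C_0$ is fixed in Step 5. Suppose that \eqref{alt} fails for maps $u_k$ with $0\in K_\lambda(u_k)$ and $\ep_k^2:=8^{n-2}\EE_k(0,8)\to0$. Here $\ep_k>0$, because $u_k$ is not constant. Since $\mu_k(B_\lambda)>\ep_*\lambda^d$, an optimal plane for $\EE_k(0,8)$ passes within distance $2\lambda$ of the origin when $k$ is large. After a rigid motion this plane is $P$, and the old origin is a point $x_k$ with $|x_k|\le2\lambda$. Then $Q_4\subset B_8(x_k)$ and $Q_2\subset B_4(x_k)$, so Lemma \ref{lin} applies.

As $\EE_k(x_k,\lambda)\le\lambda^{2-n}\ep_k^2$, the failure of \eqref{alt} implies
\begin{equation}\label{inner}
s^{-4}\int_{K_s(u_k)\cap Q_2}\big(\ep_k^{-2}\EE_k(x,s)\big)^pdx\le As^{-p}
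\end{equation}
for all $k$ and all dyadic $s$, with $A$ independent of $k$ and $s$.

Put $\tilde z=z-\ep_kf(y)$. By \eqref{limits}, $\ep_k^{-1}\tilde z\,e_k\wto0$. Along a subsequence we have, on $Q_2$,
\[
|\na w_k|^2dx\wto|\na w|^2dx+\gamma,\qquad \ep_k^{-2}|\tilde z|^2e_k\,dx\wto|z|^2|\na^2w|^2dx+\sigma ,
\]
where $\gamma$ and $\sigma$ are nonnegative measures supported in $P$. We regard them as measures on $B_2^d$. They describe the width of the concentration set. We shall prove that $\gamma$, $\sigma$ and $q$ vanish. Note that \eqref{log} gives
\begin{equation}\label{tube}
\int_{B_2^d\times B_\rho^4}\big(|\na w|^2+|z|^2|\na^2w|^2\big)=O(\rho^2)\qquad\text{as }\rho\to0 .
\end{equation}

\smallskip\noindent\emph{Step 1: $\gamma+\sigma$ is singular with respect to $\mm$.}
Let $B_s(x)\subset Q_2$ with $\dist(x,P)<s/2$. Then $x\in K_s(u_k)$ for all large $k$. Otherwise Lemma \ref{reg} would bound $e_k$ on $B_{s/2}(x)$ along a subsequence, contrary to $\theta>0$. We claim that
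\begin{equation}\label{lower}
\liminf_{k\to\infty}\ep_k^{-2}\EE_k(x,s)\ge s^{2-n}(\gamma+\sigma)(B_s(x)).
\end{equation}

Let $L_k$ be an optimal plane for $\EE_k(x,s)$. Comparison with $P$ gives $\int_{B_s(x)}\dist(\cdot,L_k)^2d\mu_k\le\ep_k^2$. Since $\mu_k\wto\theta\mm$, the planes $L_k$ converge to $P$. So $L_k$ is the graph of an affine map $\ell_k\to0$, and $\dist(\cdot,L_k)=(1+o(1))|z-\ell_k(y)|$ uniformly. It follows that $\int_{B_s(x)}|\ell_k|^2d\mu_k\le C\ep_k^2$. The quadratic forms $\ell\mapsto\int_{B_s(x)}|\ell|^2d\mu_k$ are uniformly positive on affine maps of $y$ for large $k$. Hence the coefficients of $\ell_k/\ep_k$ are bounded.

For $\varphi\in C_0(B_s(x))$ with $0\le\varphi\le1$,
\[
\ep_k^{-2}\int\varphi|z-\ell_k|^2d\mu_k\ge\ep_k^{-2}\int\varphi|\tilde z|^2d\mu_k+2\int\varphi\Big(f-\frac{\ell_k}{\ep_k}\Big)\cdot\frac{\tilde z}{\ep_k}\,d\mu_k .
\]
The last term tends to zero. Adding the contribution of $D_k(x,s)$ and taking the supremum over $\varphi$ proves \eqref{lower}.

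Fix $R<2$. Integrate the $p$-th power of \eqref{lower} over $|y|<R$, $|z|<s/2$, and recall that $2-n=-2-d$. By Fatou's lemma and \eqref{inner}, for small dyadic $s$,
\[
\int_{B_R^d}\Big(s^{-d}(\gamma+\sigma)\big(B^d_{s/2}(y)\big)\Big)^pdy\le CAs^p .
\]
Let $s\to0$. By the differentiation theorem for measures and Fatou's lemma, the absolutely continuous part of $\gamma+\sigma$ is zero.

\smallskip\noindent\emph{Step 2: $\gamma=0$.}
From now on $\phi\in C_0^\infty(B_2^d)$ and $0<\rho<1$. By \eqref{tilt},
\[
\Big|\int|\na w_k|^2\psi_\rho\,\pa_\alpha\phi\Big|\le2\|\phi\|_\infty\int_{Q_2}|\na w_k||\na\pa_\alpha w_k|\le C\|\phi\|_\infty .
\]
Letting $k\to\infty$ and then $\rho\to0$ gives $|\int\pa_\alpha\phi\,d\gamma|\le C\|\phi\|_\infty$. A measure whose first derivatives are finite measures is a $BV$ function, so it is absolutely continuous. Step 1 now gives $\gamma=0$. In particular, $\na w_k\to\na w$ in $L^2_\loc(Q_2)$.

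\smallskip\noindent\emph{Step 3: $\sigma=0$.}
Put $\chi=|z|^2\psi_\rho$ and use \eqref{S2} with $\xi=\phi(y)\chi(z)\be_\alpha$. Then
\[
T:\na\xi=e\chi\,\pa_\alpha\phi-4\chi h_{\alpha\beta}\pa_\beta\phi-4\phi h_{\alpha a}\pa_a\chi .
\]
We have $\chi\le\rho^2$, $|\na\chi|\le C|z|$ and $|\na^3\xi|\le C_\phi/\rho$. Therefore \eqref{tilt} yields
\[
\Big|\ep_k^{-2}\int|z|^2e_k\psi_\rho\,\pa_\alpha\phi\Big|\le C\|\phi\|_\infty+C_\phi\rho^2+\frac{C_\phi}\rho\int_{\spt\phi\times B_\rho^4}|\na w_k|^2 .
\]
Expanding $|z|^2=|\tilde z+\ep_kf|^2$ shows that
\[
\ep_k^{-2}|z|^2e_k\,dx\wto|z|^2|\na^2w|^2dx+\sigma+\theta|f|^2\mm .
\]
Let $k\to\infty$, using Step 2, and then $\rho\to0$, using \eqref{tube}. We obtain
\[
\Big|\int\pa_\alpha\phi\ d\big(\sigma+\theta|f|^2\mm\big)\Big|\le C\|\phi\|_\infty .
\]
As before, this measure is absolutely continuous. Hence so is $\sigma$, and $\sigma=0$ by Step 1.

\smallskip\noindent\emph{Step 4: $q=0$.}
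Let $\phi\ge0$ and use \eqref{S2} with $\xi_k=\phi(y)\psi_\rho(z)\tilde z$. Then
\begin{equation}\label{poho}
T_k:\na\xi_k=4\phi\psi_\rho\big(\tau_k+\ep_kh_{k,\alpha a}\pa_\alpha f^a\big)-4\psi_\rho h_k(\na\phi,\tilde z)+\phi T_k(\na\psi_\rho,\tilde z).
\end{equation}
We integrate, divide by $\ep_k^2$, and let first $k\to\infty$ and then $\rho\to0$.

For the first term, put $v_\alpha=\be_\alpha+\ep_k\pa_\alpha f$. Since $h_k(v_\alpha,v_\alpha)\ge0$,
\[
\ep_k^{-2}\big(\tau_k+\ep_kh_{k,\alpha a}\pa_\alpha f^a\big)\ge-\ep_k^{-1}h_{k,\alpha a}\pa_\alpha f^a-h_{k,ab}\pa_\alpha f^a\pa_\alpha f^b .
\]
By \eqref{limits}, the right-hand side converges to $\frac\theta4|\na f|^2\mm-\frac\theta4|\na f|^2\mm=0$. So the first term has nonnegative lower limit.

By \eqref{tilt}, the contribution of the second term is bounded in absolute value by
\[
C_\phi\Big(\ep_k^{-2}\int_{\spt\phi\times B_\rho^4}|\tilde z|^2e_k\Big)^{1/2}.
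\]
Since $\sigma=0$, its upper limit as $k\to\infty$ is $O(\rho)$ by \eqref{tube}.

The third term is supported away from $P$. Its contribution converges to $\int\phi\,T^w(\na\psi_\rho,z)$, where $T^w$ is the tensor $T$ of $w$. Substitute $\rho z$ for $z$ and apply dominated convergence with \eqref{log}. As $\rho\to0$, the integral converges to the same expression with $\rho=1$ and with $q(y)\na^2\log|z|$ in place of $\na^2w$. For this Hessian, $h_{ab}=|q|^2|z|^{-4}\delta_{ab}$ and $e=4|q|^2|z|^{-4}$, so $T_{ab}=0$. The third term therefore contributes zero.

It remains to compute the right-hand side of \eqref{S2}. By Step 2, it converges as $k\to\infty$ to the corresponding expression for $w$ and $\xi=\phi\psi_\rho z$. The terms in which $\phi$ is differentiated are bounded by $C_\phi\rho^{-1}\int_{B_2^d\times B_\rho^4}|\na w|^2=O(\rho)$. In the other terms we again substitute $\rho z$ for $z$ and use \eqref{log}. With $r=|z|$, the limit of $\rho^2g_{ab}$ is $|q|^2r^{-4}z^az^b$. In $\R^4$,
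\[
\divv(\psi(r)z)=4\psi+r\psi',\qquad \Delta(\psi(r)z)=(\psi''+5\psi'/r)z .
\]
Since $(4\psi+r\psi')''=(r\psi''+5\psi')'=r\psi'''+6\psi''$, the right-hand side converges to
\[
-|\mathbb S^3|\int_0^\infty\big(r^2\psi'''+6r\psi''\big)dr\int\phi|q|^2dy=-4|\mathbb S^3|\int\phi|q|^2dy .
\]
We have shown that this number is nonnegative. Hence $q=0$ in $B_2^d$.

\smallskip\noindent\emph{Step 5: conclusion.}
Now $w$ is biharmonic in $Q_2$, with $\int_{Q_2}|\na w|^2\le1$. Also $f$ is harmonic, with $\theta\int|f|^2\le1$. Let $\ell$ be the first-order Taylor polynomial of $f$ at $0$. Interior estimates give $|\na w|+|\na^2w|\le C(n)$ on $Q_1$ and $\theta|f-\ell|^2\le C(n)|y|^4$ on $B_1^d$. Use the graph of $\ep_k\ell$ as a competitor, and note that $B_\lambda(x_k)\subset B_{3\lambda}$. Since $\gamma=\sigma=0$,
\begin{align*}
\limsup_{k\to\infty}\frac{\EE_k(x_k,\lambda)}{\ep_k^2}
&\le\lambda^{2-n}\Big(\int_{B_{3\lambda}}\big(|\na w|^2+2|z|^2|\na^2w|^2\big)+2\theta\int_{B_{3\lambda}^d}|f-\ell|^2\Big)\\
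&\le C(n)\lambda^2 .
\end{align*}
If $C_0>8^{n-2}C(n)$, then \eqref{alt} holds for large $k$. This is a contradiction.
\end{proof}

\subsection{Summation over scales}

\begin{proof}[Proof of Proposition \ref{carl}]
Fix a Lipschitz function $\zeta$ with $\mathbf 1_{B_1}\le\zeta\le\mathbf 1_{B_2}$. For $t\le\frac18$ put
\[
S(t)=t^{-4}\int_{K_t}\zeta(x)\EE(x,t)^pdx,\qquad
I(x,r,t)=r^{-d}t^{-4}\int_{K_t\cap B_{4r}(x)}\EE(x',t)^pdx' .
\]
By \eqref{pack}, $S(t)\le C$. Let $\lambda\le\lambda_0$ be dyadic, let $\kappa>0$, and take $\delta$ from Proposition \ref{decay}. In this proof, $C$ and $C_1$ are independent of $\lambda$ and $\kappa$.

Let $r\le2^{-10}$ be dyadic and let $x\in K_{\lambda r}\cap B_2$. By \eqref{nest}, $x\in K_{8r}$ and $B_{4r}(x)\subset K_{16r}$. For $x'\in B_{4r}(x)$ we have $\EE(x,8r)\le C\EE(x',16r)$. Thus $\EE(x,8r)^p\le CI(x,r,16r)$. Proposition \ref{decay}, rescaled, and the boundedness of $\EE$ give
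\begin{equation}\label{point}
\EE(x,\lambda r)^p\le C\lambda^{2p}I(x,r,16r)+\kappa\sum_{s\text{ dyadic}}s^pI(x,r,sr)+C\,\mathbf 1_{\{\EE(x,8r)>\delta\}} .
\end{equation}

By \eqref{pack}, $|K_{\lambda r}\cap B_{4r}(x')|\le C(\lambda r)^4r^d$ for $x'\in B_3$. Also $\zeta(x)\le\zeta(x')+Cr$ when $|x-x'|<4r$. Fubini's theorem and another use of \eqref{pack} therefore give
\[
(\lambda r)^{-4}\int_{K_{\lambda r}}\zeta(x)I(x,r,t)\,dx\le C\big(S(t)+r\big).
\]
Integrating \eqref{point}, we obtain
\begin{equation}\label{rec}
S(\lambda r)\le C_1\lambda^{2p}S(16r)+C_1\kappa\sum_{s\text{ dyadic}}s^pS(sr)+C_{\lambda,\kappa}\big(r+b(8r)\big),
\end{equation}
with $b$ as in Lemma \ref{few}. Fix $\lambda$ and $\kappa$ so that $C_1\lambda^{2p}+C_1\kappa\sum_ss^p\le\frac12$. This also fixes $\delta$.

Let $A_J=\sum_{i=3}^JS(2^{-i})$. Since $S$ is bounded, shifting either end of the range of summation by $l$ places changes the sum by at most $Cl$. Sum \eqref{rec} over $r=2^{-10},\dots,2^{-J}$. Using $\sum_ll2^{-lp}<\infty$ and Lemma \ref{few}, we find $A_J\le\frac12A_J+C'$, with $C'=C'(n,N,\Lambda,p)$. Letting $J\to\infty$ completes the proof.
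\end{proof}

We prove Theorem \ref{est} in a stronger form, which is needed for slicing. Write $\varphi_t=t^{-n}\varphi(\cdot/t)$ and define
\[
\MM_ju(x)=\sup\big\{|\varphi_t*\na^ju(x)|:\ 0<t\le1,\ \varphi\in C_0^\infty(B_1),\ \|\varphi\|_{C^j}\le1\big\},
\]
where $\na^ju$ is the distributional derivative. We also fix a standard mollifier $\eta\in C_0^\infty(B_1)$.

\begin{proposition}\label{max}
If $u\in\St(B_4)$ and $j\ge1$, then $\int_{B_1}(\MM_ju)^{4/j}dx\le C(n,N,\Lambda,j)$.
\end{proposition}

\begin{proof}
Fix $x\in B_1$. Let $r$ be the largest dyadic number $r\le\frac18$ with $x\notin K_r$, and put $r=0$ if there is none. Moving $j-1$ derivatives onto $\varphi_t$ gives
\[
|\varphi_t*\na^ju(x)|\le Ct^{-j}D(x,t)^{1/2}.
\]
For $t>\frac1{32}$ this is bounded by $C$. For $\frac r2<t\le\frac1{32}$, choose a dyadic $s\in[2t,4t)$. Then $x\in K_s$, and the expression is at most $Cs^{-j}\EE(x,s)^{1/2}$. For $t\le\frac r2$, Lemma \ref{reg} gives the bound $Cr^{-j}D(x,r)^{1/2}$ instead. This is at most $C$ if $r=\frac18$. Otherwise $x\in K_{2r}$, and it is at most $Cr^{-j}\EE(x,2r)^{1/2}$. In all cases,
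\[
(\MM_ju(x))^{4/j}\le C+C\sum_{s\le1/8\text{ dyadic}}s^{-4}\mathbf 1_{K_s}(x)\,\EE(x,s)^{2/j}.
\]
Now apply Proposition \ref{carl} with $p=2/j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{est}]
By the Morrey estimate, scaling and covering, it suffices to consider $u\in\St(B_4)$. As $t\to0$, the functions $\eta_t*\na^ju$ converge to the classical derivative outside the null set $\sing(u)$. They are dominated by $C\MM_ju$. So Proposition \ref{max} gives the integral bound. If $j\le4$, the convergence holds in $L^{4/j}(B_1)$ by dominated convergence. The distributional derivative then agrees with the classical one.
\end{proof}

\section{Proof of the energy identity}

\subsection{Reduction to dimension $4$}\label{ss:red}

Let $u_k,u,\nu$ be as in Theorem \ref{main}. The question is local, so we may assume that all $u_k$ lie in one class $\St$. We have
\begin{equation}\label{null}
|\Delta u_k|^2-|\na^2u_k|^2=\pa_i\big(\Delta u_k\cdot\pa_iu_k-\pa_{il}u_k\cdot\pa_lu_k\big),
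\end{equation}
and $\na u_k\to\na u$ in $L^2_\loc$. Hence $\mu_k\wto|\na^2u|^2dx+\nu$.

For completeness we recall why $\nu$ is rectifiable. The Morrey bound gives $\nu(B_r)\le\Lambda r^d$, so $\nu\ll\HH^d$. For $\HH^d$-a.e.\ $x$,
\begin{equation}\label{generic}
r^{-d}\int_{B_r(x)}\big(|\na^2u|^2+|\na u|^4\big)\to0\qquad\text{as }r\to0 .
\end{equation}
At such a point of $\spt\nu$, Lemma \ref{reg} shows that $\liminf_{r\to0}r^{-d}\nu(B_r(x))\ge\ep_*$. Fix $t\in(1,2)$ and let $t^2\rho<r$. Average the inequality $\Phi_k(x,\rho')\le\Phi_k(x,r')$ over $\rho'\in(\rho,t\rho)$ and $r'\in(r/t,r)$, and let $k\to\infty$. By \eqref{Hbound} and \eqref{generic},
\[
(t\rho)^{-d}\nu(B_\rho(x))\le(r/t)^{-d}\nu(B_r(x))+o(1)\qquad\text{as }\rho,r\to0 .
\]
As $t>1$ is arbitrary, the $d$-density of $\nu$ exists and is positive and finite $\nu$-almost everywhere. By Preiss's theorem \cite{Pr}, a measure with this property is $d$-rectifiable.

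Fix $x\in\Sigma$ at which \eqref{generic} holds and at which the rescalings of $\nu$ converge to $\Theta(x)\HH^d\llcorner T_x\Sigma$. Almost every point of $\Sigma$ has these properties. Rotate so that $T_x\Sigma=P$, and write $\Theta=\Theta(x)$. A diagonal argument gives a subsequence and radii $\varrho_k\to0$ such that the maps $u_k(x+\varrho_k\,\cdot)$, again denoted by $u_k$, satisfy
\[
u_k\in\St(B_{10}),\qquad \mu_k\wto\Theta\mm,\qquad \na u_k\to0\ \text{ in }L^2(B_{10}).
\]
By Lemma \ref{cacc}, $\int_{Q_3}\tau_k\to0$. By Lemma \ref{reg}, all derivatives of $u_k$ tend to zero locally uniformly off $P$.

\begin{lemma}[Choice of slices]\label{slice}
There are points $y_k\in B_1^d$ such that $u_k$ is smooth near $\{y_k\}\times\overline{B_1^4}$ and
\begin{gather}
\sup_{0<r\le1}r^{-d}\int_{B_r^d(y_k)\times B_2^4}\tau_k\to0,\label{sl1}\\
\sup_k\int_{B_1^4}\MM_ju_k(y_k,z)^{4/j}dz<\infty\qquad\text{for every }j\ge1,\label{sl2}\\
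\int_{B_1^4}e_k(y_k,z)\,dz\to\Theta .\label{sl3}
\end{gather}
\end{lemma}

\begin{proof}
Almost every slice misses $\sing(u_k)$, since this set is $\HH^d$-null. By the maximal inequality, \eqref{sl1} holds outside sets whose measure tends to zero. By Proposition \ref{max} and Chebyshev's inequality, the $j$-th integral in \eqref{sl2} is bounded independently of $k$ outside a set of measure $2^{-j-1}|B_1^d|$. It therefore suffices to show that
\[
F_k(y)=\int e_k(y,z)\psi_2(z)\,dz
\]
converges to $\Theta$ in measure on $B_1^d$. We argue as in Allard's constancy lemma \cite{Al2}.

By Theorem \ref{est}, $\na^3u_k$ is bounded in $L^{4/3}(Q_2)$. The one-dimensional Gagliardo--Nirenberg inequality and the boundedness of $u_k$ give
\[
\int_{Q_2}|\pa_\alpha u_k|^4\le C\int_{Q_3}\big(\tau_k+|\na u_k|^2\big)\to0 .
\]
Take $\xi=\varphi\be_\alpha$ in \eqref{S1}, with $\varphi\in C_0^\infty(Q_2)$, and integrate by parts once on the right. This gives
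\[
\int e_k\pa_\alpha\varphi=\int V^k_{\alpha i}\pa_i\varphi,\qquad V^k_{\alpha i}=2h_{k,\alpha i}-2\pa_i\Delta u_k\cdot\pa_\alpha u_k ,
\]
and $V^k\to0$ in $L^1(Q_2)$. Choosing $\varphi=\phi(y)\psi_2(z)$, we get
\[
\pa_\alpha F_k=\pa_\beta A^k_{\alpha\beta}-B^k_\alpha\quad\text{in }B_2^d,\qquad A^k,B^k\to0\quad\text{in }L^1(B_2^d).
\]

Extend $A^k$ and $B^k$ by zero, and let $U_k$ be the Newtonian potential of $\pa_{\alpha\beta}A^k_{\alpha\beta}-\pa_\alpha B^k_\alpha$ in $\R^d$. Then $F_k-U_k$ is harmonic in $B_2^d$, so $U_k$ is locally integrable there. In the sense of distributions, $U_k\to0$ and $F_k\to\Theta$. Hence $F_k-U_k\to\Theta$ uniformly on $B_1^d$. The weak type $(1,1)$ Calder\'on--Zygmund inequality, applied to mollifications of $U_k$, shows that $U_k\to0$ in measure on $B_1^d$.
\end{proof}

We translate each map so that $y_k=0$. In the original variables, this corresponds to the point $x_k=x+\varrho_ky_k$.

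\subsection{Construction of the bubbles}

A \emph{scale} is a sequence $(z_k,r_k)$ with $z_k\in B_1^4$ and $0<r_k\to0$. Two scales are \emph{separated} if they satisfy \eqref{sep}.

Given a scale, the maps $u_k((0,z_k)+r_k\,\cdot)$ are bounded in $H^2_\loc(\R^n)$. Let $\omega$ be a weak limit along a subsequence. It is weakly biharmonic by \cite[Section 3]{Sch}; see also \cite[Section 2.2]{GJXZ}. By \eqref{sl1}, $\na\na_y\omega=0$. Since $\omega$ is bounded, it is independent of $y$. It is thus a weakly biharmonic map on $\R^4$, and is smooth by \cite{W1}.

Suppose that $\omega$ is not constant. Then $z_k\to0$, because $\na u_k\to0$ locally uniformly off $P$. Regard $\omega$ as a map on $\R^n$, and let $\MM_j^\infty$ be defined like $\MM_j$, but with all $t>0$ allowed. Weak convergence gives, for every $z$,
\begin{equation}\label{fatou}
\MM_j^\infty\omega(0,z)\le\liminf_{k\to\infty}r_k^j\,\MM_ju_k(0,z_k+r_kz).
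\end{equation}
By \eqref{sl2} and Fatou's lemma, $\MM^\infty_j\omega(0,\cdot)\in L^{4/j}(\R^4)$ for every $j$. In particular, $\na\omega\in L^4(\R^4)$ and $\na^2\omega\in L^2(\R^4)$. Integrating \eqref{null} for $\omega$ against cutoff functions of large radius then shows that
\begin{equation}\label{gap}
E(\omega,\R^4)=\int_{\R^4}|\na^2\omega|^2>\frac{\ep_*}{|B_1^d|}.
\end{equation}
The lower bound holds because otherwise Lemma \ref{reg}, applied on arbitrarily large balls of $\R^n$, would give $\na\omega=0$.

We now select scales $(z_k^i,r_k^i)$ one after another, passing to a subsequence each time. We require each new scale to be separated from the earlier ones and to have a nonconstant limit $\omega_i$. Put
\[
\omega_{i,k}(y,z)=\omega_i\Big(\frac{z-z_k^i}{r_k^i}\Big),\qquad E_i=E(\omega_i,\R^4).
\]
The selection stops after finitely many steps. Indeed, by \eqref{sep}, the functions $|\na^2\omega_{i,k}|$ are asymptotically orthogonal in $L^2(\R^4)$. So if $l$ scales have been chosen, \eqref{fatou}, Fatou's lemma and \eqref{sl2} give
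\[
\sum_{i=1}^lE_i\le C\liminf_{k\to\infty}\int_{B_1^4}\MM_2u_k(0,z)\sum_{i=1}^l|\na^2\omega_{i,k}|\,dz\le C\Big(\sum_{i=1}^lE_i\Big)^{1/2},
\]
with $C$ independent of $l$. In view of \eqref{gap}, $l$ is bounded.

We thus obtain $\omega_1,\dots,\omega_l$ with the following maximality property. Along any further subsequence, a scale separated from all the chosen ones has only constant limits.

\subsection{Estimate of the remainder}

\begin{proof}[Proof of Theorem \ref{main}]
Put $R_k=u_k-\sum_i\omega_{i,k}$. Its restriction to $y=0$ is the remainder in the statement. Fix $j\ge1$. We first show that
\begin{equation}\label{beta}
\beta_k:=\sup\big\{t^j|\eta_t*\na^jR_k(0,z)|:\ z\in B_1^4,\ 0<t\le1\big\}\to0 .
\end{equation}
It suffices to prove that, for any $z_k\in B_1^4$ and $t_k\in(0,1]$, the gradients of $R_k((0,z_k)+t_k\,\cdot)$ tend to zero as distributions along a subsequence. After passing to a subsequence, one of three cases occurs.

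If $t_k$ is bounded below, we use that $\na u_k\to0$ in $L^2$ and $\na\omega_{i,k}\wto0$ in $L^4(\R^4)$.

If $(z_k,t_k)$ is a scale separated from all the chosen ones, then the rescaled $u_k$ converge to a constant by maximality. The gradient of each rescaled $\omega_{i,k}$ tends to zero weakly in $L^4(\R^4)$, by separation and the scale invariance of this norm.

In the remaining case, $t_k/r_k^i\to c\in(0,\infty)$ and $(z_k-z_k^i)/r_k^i\to z_0$ for one index $i$, and the scale is separated from the others. The rescalings of $u_k$ and of $\omega_{i,k}$ then have the same limit $\omega_i(z_0+cz)$. The other bubbles are treated as in the second case. This proves \eqref{beta}.

Next, let $G_k(z)=\MM_{j+1}R_k(0,z)$. By \eqref{sl2} and the bounds for $\MM^\infty_{j+1}\omega_i$, the integrals $\int_{B_1^4}G_k^{4/(j+1)}$ are bounded. Since $\pa_t\eta_t=-\divv\big((x\eta)_t\big)$, we have $|\pa_t(\eta_t*\na^jR_k)(0,z)|\le CG_k(z)$. As $R_k$ is smooth near the slice, integration in $t$ gives
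\[
|\na^jR_k(0,z)|\le CtG_k(z)+t^{-j}\beta_k\qquad(0<t\le1).
\]
Optimizing in $t$ yields
\[
|\na^jR_k(0,z)|\le C\beta_k^{\frac1{j+1}}G_k(z)^{\frac j{j+1}}+C\beta_k .
\]
Therefore $\int_{B_1^4}|\na^jR_k(0,z)|^{4/j}dz\to0$ for every $j$. The embedding $W^{4,1}(B_1^4)\subset L^\infty(B_1^4)$ and the Poincar\'e inequality show that the oscillation of $R_k(0,\cdot)$ tends to zero. This proves \eqref{noneck}.

Finally, we combine the case $j=2$ with \eqref{sl3}, the asymptotic orthogonality of the bubbles, and \eqref{gap}:
\[
\Theta=\lim_{k\to\infty}\int_{B_1^4}|\na^2u_k(0,z)|^2dz=\lim_{k\to\infty}\int_{B_1^4}\Big|\sum_{i=1}^l\na^2\omega_{i,k}\Big|^2dz=\sum_{i=1}^lE(\omega_i,\R^4).
\]
This is \eqref{identity}. By \eqref{gap}, the number of bubbles satisfies $1\le l\le|B_1^d|\Theta/\ep_*$.
\end{proof}

\subsection{A concluding remark on sharpness}

Suppose that $N$ admits a nonconstant smooth biharmonic map $\omega\colon\R^4\to N$ with $\na^2\omega\in L^2$. For $N=\mathbb S^4$, the inverse stereographic projection is an example. The maps $u_k(y,z)=\omega(kz)$ are smooth and biharmonic, hence stationary, and they have bounded energy on $B_2$. Since $\omega$ is not a polynomial,
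\[
\int_{B_1}|\na^ju_k|^s\,dx\ge c\,k^{js-4}\qquad\text{for large }k,
\]
with $c=c(j,s)>0$. This is unbounded when $s>4/j$. So none of the exponents in Theorem \ref{est} can be increased for any target that carries a bubble. Our results concern the extrinsic bienergy on Euclidean domains; we have not treated intrinsic bienergies or curved domains.

\end{document}
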